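# Optimal second-order estimates in anisotropic elliptic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the stress field $\mathcal A(\nabla u)$ of an elliptic system $-\operatorname{div}\mathcal A(\nabla u)=f$ with $p$-growth gains a full derivative over $f$, in the absence of radial or variational structure. For $p\ge2$ we prove that $f\in L^q$ implies $\mathcal A(\nabla u)\in W^{1,q}$ whenever $q>1$ and
$$\frac{np'}{n+p'}\le q\le\frac{np'}{n-2+p'} .$$
This holds locally, and up to the boundary for Dirichlet and Neumann problems. Both endpoints are optimal, already for functionals built upon smooth uniformly convex norms. For every $p<2$ and $n\ge3$ we construct such a functional with a $C^1$ minimizer whose stress is not even of bounded variation. The admissible pairs $(p,q)$ are thereby completely described in every dimension $n\ge3$.

## 1. Introduction

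Let $\Omega$ be a bounded open set in $\mathbb R^n$, $n\ge2$, let $p>1$, and let $H$ be a norm on $\mathbb R^{N\times n}$. Minimizers $u:\Omega\to\mathbb R^N$ of the functional
$$J_H(u)=\frac1p\int_\Omega H(\nabla u)^p\,dx-\int_\Omega f\cdot u\,dx$$
solve the system
$$-\operatorname{div}\mathcal A(\nabla u)=f\quad\text{in }\Omega,\tag{1.1}$$
with $\mathcal A=\mathcal A_H:=H^{p-1}\nabla H$. We study these systems and their non-variational analogues, under either the Dirichlet condition
$$u=0\quad\text{on }\partial\Omega\tag{1.2}$$
or the Neumann condition
$$\mathcal A(\nabla u)\nu=0\quad\text{on }\partial\Omega.\tag{1.3}$$
The question is whether the divergence of the stress controls its whole gradient:
$$\|\mathcal A(\nabla u)\|_{W^{1,q}(\Omega)}\le c\,\|f\|_{L^q(\Omega)}.\tag{1.4}$$

Much is known for scalar equations. Avelin, Kuusi and Mingione [3] obtained every fractional order of differentiability below one for measure data. Estimate (1.4) with $q=2$ is due to Cianchi and Maz'ya [7] in the isotropic case, and to Antonini, Cianchi, Ciraolo, Farina and Maz'ya [2] for anisotropic norms. De Filippis, Kuusi and Mingione [9, 10] recently proved local estimates for $1<q<2+\varepsilon$, and for all finite $q>1$ in the case of the $p$-Laplacian with $p>2$.

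For systems, the available results rely on special structure. The $p$-Laplace system satisfies (1.4) with $q=2$ if $p>2(2-\sqrt2)$ [8, 4]. Its symmetric-gradient version has been treated for restricted ranges of $p$, see [14] and the references there. For general systems one has fractional estimates of the type introduced by Simon [19], and gradient integrability in a limited range of exponents [6, 15]. We are not aware of earlier estimates of the form (1.4) for general systems with $p\ne2$.

We show that (1.4) holds for all systems with $p\ge2$ when $q$ lies in an explicit closed interval, which always contains $p'=p/(p-1)$. We also show that it fails for all other pairs $(p,q)$ when $n\ge3$.

Two tools of the scalar theory are missing. Solutions of homogeneous systems may be unbounded [20], and the $L^2$ estimate, which is the starting point of [10], turns out to be false. We replace them by a compactness theorem: if a sequence of stress fields is bounded in a suitable space $W^{1,t}$ and the data tend to zero, then the gradients of the stress fields are precompact in measure. The difficult part concerns the set where the limit vanishes, which may have positive measure. The estimates then follow from a level-set argument in the manner of Caffarelli and Peral [5]. We combine it with the alternative between a degenerate and a linear regime, which comes from [11] and was used at second order in [10].

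In the counterexamples we prescribe the gradient and the stress first, and construct the integrand afterwards, as in [20, 17]. We do so by designing the scalar product of the stress at one point with the gradient at another. For $p<2$ this kernel lives on a manifold that parametrizes the rescalings of a self-similar solution.

## 2. Main results

We assume that $\mathcal A:\mathbb R^{N\times n}\to\mathbb R^{N\times n}$ is continuous, of class $C^1$ away from $0$, and that $\mathcal A(0)=0$. We require that, for $\xi\ne0$,
$$\nabla\mathcal A(\xi)\eta\cdot\eta\ge\lambda|\xi|^{p-2}|\eta|^2,\qquad|\nabla\mathcal A(\xi)|\le\Lambda|\xi|^{p-2},\tag{2.1}$$
$$|\nabla\mathcal A(\xi)-\nabla\mathcal A(\eta)|\le|\xi|^{p-2}\,\omega\Big(\frac{|\xi-\eta|}{|\xi|}\Big)\quad\text{if }|\xi-\eta|\le\frac{|\xi|}2.\tag{2.2}$$
Here $\lambda,\Lambda>0$, and $\omega$ is any modulus of continuity. No symmetry of $\nabla\mathcal A$ is needed, and (2.2) is automatic for homogeneous fields.

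In particular, $\mathcal A_H$ is admissible if $H^2$ is of class $C^2$ with positive definite Hessian away from $0$. This is the hypothesis made on $H$ in [2]. We call such a norm *regular* if it is also $C^\infty$ away from $0$.

Set
$$q_-=\frac{np'}{n+p'},\qquad q_+=\frac{np'}{n-2+p'},$$
and consider the conditions
$$p\ge2,\qquad q>1,\qquad q_-\le q\le q_+.\tag{2.3}$$
They imply that $q\le2$ and that $L^q$ embeds in the dual of $W^{1,p}$. Solutions are therefore ordinary weak solutions.

**Theorem 2.1 (Local estimate).** *Assume (2.1)–(2.3). Let $f\in L^q_{\rm loc}(\Omega)$ and let $u\in W^{1,p}_{\rm loc}(\Omega)$ solve (1.1). Then $\mathcal A(\nabla u)\in W^{1,q}_{\rm loc}(\Omega)$, and*
$$\|\nabla(\mathcal A(\nabla u))\|_{L^q(B_R)}\le c\,\|f\|_{L^q(B_{2R})}+c\,R^{\frac nq-n-1}\|\mathcal A(\nabla u)\|_{L^1(B_{2R})}$$
*whenever $B_{2R}\Subset\Omega$, with $c=c(n,N,p,q,\lambda,\Lambda,\omega)$.*

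**Theorem 2.2 (Global estimate).** *Assume (2.1)–(2.3), and let $\Omega$ be a bounded connected open set of class $C^2$. Let $f\in L^q(\Omega)$ and let $u\in W^{1,p}(\Omega)$ be a weak solution to (1.1) under either (1.2) or (1.3). Then $\mathcal A(\nabla u)\in W^{1,q}(\Omega)$, and (1.4) holds with $c=c(n,N,p,q,\lambda,\Lambda,\omega,\Omega)$.*

The maps in the next two theorems are compactly supported in an arbitrary bounded open set $\Omega$, so they satisfy both boundary conditions.

**Theorem 2.3 (Optimality of the range).** *Let $p\ge2$ and $q>1$, with $q\notin[q_-,q_+]$. There exist $N$ and a regular norm $H$ such that, for $\mathcal A=\mathcal A_H$, the following holds.*

(i) *If $q>q_+$, there is a compactly supported $u\in W^{1,p}(\Omega)$ with $f\in L^\infty(\Omega)$ and $\mathcal A(\nabla u)\notin W^{1,q}(\Omega)$.*

(ii) *If $q<q_-$, there is no constant $c$ such that (1.4) holds for all $u\in C_0^\infty(\Omega)$.*

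**Theorem 2.4 (Subquadratic growth).** *Let $1<p<2$ and $n\ge3$. There exist $N$, a regular norm $H$ and $u\in C^1_0(\Omega)$ such that*
$$\operatorname{div}\mathcal A_H(\nabla u)\in L^\infty(\Omega),\qquad\mathcal A_H(\nabla u)\notin BV(\Omega).$$
*If $n=2$ and $q>p$, the same is true with $W^{1,q}$ in place of $BV$.*

In Theorems 2.3(i) and 2.4, regularity fails in a ball where $f=0$.

**Corollary 2.5.** *Let $n\ge3$ and $p,q>1$. Estimate (1.4) holds for all $N$, all fields satisfying (2.1)–(2.2) and all bounded data if and only if (2.3) holds. In every dimension $n\ge2$, it holds in this generality with $q=2$ if and only if $p=2$ or $n=2<p$.*

We leave open the case $n=2$, $p<2$, $q\le p$. We also do not decide whether the isotropic $p$-Laplace system satisfies the $L^2$ estimate for $p$ close to $1$. Theorem 2.4 shows that a proof would have to use more than uniform convexity.

## 3. The field $\mathcal A$ and a first-order system

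In Sections 3–6 we have $p\ge2$, and $\mathfrak A$ denotes the class of fields satisfying (2.1)–(2.2) with fixed $\lambda,\Lambda,\omega$. A *solution* is a map $u\in W^{1,p}$ satisfying (1.1) for some $\mathcal A\in\mathfrak A$ and $f\in L^1$. We write $(g)_U$ for the mean of $g$ over $U$, and $\mathcal M$ for the maximal operator.

Given $u$, set
$$Z=|\nabla u|^{p-2}\nabla u,\qquad F=|\nabla u|^{\frac{p-2}2}\nabla u=|Z|^{\beta-1}Z,\qquad\beta=\frac{p'}2\le1.$$
Then $\nabla u=\mathcal G(Z)$ and $\mathcal A(\nabla u)=\mathcal T(Z)$, where $\mathcal G(\zeta)=|\zeta|^{p'-2}\zeta$ and $\mathcal T=\mathcal A\circ\mathcal G$. By (2.1), $\mathcal T$ is Lipschitz and $|\mathcal T(\zeta)|\approx|\zeta|$. It therefore suffices to estimate $Z$. We shall use the standard inequalities
$$\big||\xi|^{\gamma-1}\xi-|\eta|^{\gamma-1}\eta\big|\approx(|\xi|+|\eta|)^{\gamma-1}|\xi-\eta|\qquad(\gamma>0),\tag{3.1}$$
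$$(\mathcal A(\xi)-\mathcal A(\eta))\cdot(\xi-\eta)\ge c\,(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2.\tag{3.2}$$

The class $\mathfrak A$ is compact in $C^1_{\rm loc}(\mathbb R^{N\times n}\setminus\{0\})$. It is invariant under rotations of $\mathbb R^n$ and under $\mathcal A\mapsto s^{1-p}\mathcal A(s\,\cdot)$ for $s>0$. Hence, for $r,\mu>0$, the substitution
$$Z\mapsto\frac{Z(x_0+r\,\cdot)}{r\mu},\qquad f\mapsto\frac{f(x_0+r\,\cdot)}\mu\tag{3.3}$$
transforms solutions into solutions.

For $\zeta\ne0$ and $\xi=\mathcal G(\zeta)$, put
$$a=|\xi|^{2-p}\nabla\mathcal A(\xi),\qquad S=|\zeta|^{2-p'}\nabla\mathcal G(\zeta)=\mathrm{Id}+(p'-2)\frac{\zeta\otimes\zeta}{|\zeta|^2}.$$
Then $\nabla\mathcal T(\zeta)=aS$. For $X=(X_1,\dots,X_n)\in(\mathbb R^{N\times n})^n$, define
$$\mathcal L(\zeta)X=\Big(\sum_i(aSX_i)e_i,\ \big((SX_i)e_k-(SX_k)e_i\big)_{i,k}\Big).$$
As $\mathcal A$ and $\zeta$ vary, these linear maps form a compact set $\mathfrak L$.

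**Lemma 3.1.** *If $u$ is a solution and $Z\in W^{1,1}$, then*
$$\mathcal L(Z)\nabla Z=(-f,0)\quad\text{a.e. in }\{Z\ne0\}.\tag{3.4}$$
*Moreover, for $1<s<\infty$, $\mathcal L\in\mathfrak L$ and $Y\in W^{1,s}(\mathbb R^n)$,*
$$\|\nabla Y\|_{L^s}\le c_s\|\mathcal L\nabla Y\|_{L^s}.\tag{3.5}$$

*Proof.* The first component of (3.4) is the chain rule. For the second, note that for a.e. $x$ the maps $y\mapsto r^{-1}(Z(x+ry)-Z(x))$ converge in $L^1(B_1)$ to $\sum_iy_i\partial_iZ(x)$ as $r\to0$. If $Z(x)\ne0$, then (3.1) gives
$$|\mathcal G(\zeta)-\mathcal G(Z(x))|\le c|Z(x)|^{p'-2}|\zeta-Z(x)|.$$
Thus the curl-free fields $r^{-1}(\nabla u(x+ry)-\nabla u(x))$ converge in $L^1(B_1)$ to $\sum_iy_i\nabla\mathcal G(Z(x))\partial_iZ(x)$. The limit is curl-free, which is the claim.

Inequality (3.5) follows from Mikhlin's theorem once the symbol is known to be injective. Let $X_i=k_iY$, with $k\in\mathbb R^n\setminus\{0\}$, and suppose that $\mathcal LX=0$. The second component gives $SY=v\otimes k$ for some $v\in\mathbb R^N$. The first then gives $a(v\otimes k)\cdot(v\otimes k)=0$. Hence $Y=0$. ∎

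The next lemma is a variable-coefficient form of a familiar compactness principle, see [18].

**Lemma 3.2.** *Let $t>1$, let $U$ be a ball, and let $E\subset U$ be measurable. Suppose that $Y_j\rightharpoonup Y$ in $W^{1,t}(U)$. Suppose also that the measurable maps $\mathcal L_j:E\to\mathfrak L$ converge a.e. to $\mathcal L_\infty$, and that $\mathcal L_j\nabla Y_j\to0$ in measure on $E$. Then $\nabla Y_j\to\nabla Y$ in measure on $E$.*

*Proof.* Fix $s\in(1,t)$. The sequence $\mathcal L_\infty\nabla Y_j$ is bounded in $L^t(E)$ and tends to zero in measure, hence in $L^s(E)$. Therefore $\mathcal L_\infty\nabla Y=0$ on $E$, and we may assume that $Y=0$.

Along a subsequence, $|\nabla Y_j|^s\rightharpoonup g$ in $L^{t/s}(U)$. Let $x_0\in E$ and let $\eta$ be a cut-off function. Applying (3.5) to $\eta Y_j$ and letting $j\to\infty$ gives
$$\int\eta^sg\le c\int_E\eta^s|\mathcal L_\infty-\mathcal L_\infty(x_0)|^sg+c\int_{U\setminus E}\eta^sg.$$
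Take $\chi_{B_r(x_0)}\le\eta\le\chi_{B_{2r}(x_0)}$, divide by $r^n$ and let $r\to0$. It follows that $g=0$ a.e. in $E$. ∎

## 4. Homogeneous systems

Let $D$ be either $\mathbb R^n$ or an open half-space with $0\in\overline D$. In this section, the *model problem* is the system $\operatorname{div}\mathcal A(\nabla u)=0$ in $D\cap B_2$, with (1.2) or (1.3) on $\partial D\cap B_2$.

**Lemma 4.1.** (i) *If $u$ is a solution and $f$ is smooth, then $F\in W^{1,2}_{\rm loc}$. In the setting of Theorem 2.2, if $f\in C_0^\infty(\Omega)$, then $F\in W^{1,2}(\Omega)$.*

(ii) *Let $u$ solve the model problem and belong to $W^{1,p}(D\cap B_\varrho)$ for all $\varrho<2$. Extend $F$ evenly across $\partial D$. Then*
$$\int_B|\nabla F|^2\le\frac c{r^2}\int_{8B}|F-F_0|^2\tag{4.1}$$
*for every matrix $F_0$ and every ball $B$ of radius $r$ with $8B\Subset B_2$.*

*Proof.* The interior assertions are the classical outcome of the difference quotient method [13, Chapter 8]. Near the boundary we have $f=0$. Flattening the boundary leads to a system $\operatorname{div}\mathcal B(x,\nabla u)=0$ in a half-ball. The field $\mathcal B$ satisfies (2.1) with other constants, and $|\nabla_x\mathcal B|\le\kappa|\xi|^{p-1}$. In case (ii), $\kappa=0$.

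For $\mu>0$, let $u_\mu$ solve the system associated with $\mathcal B(x,\xi)+\mu\xi$. We impose $u_\mu=u$ on the curved part of the boundary, and the Dirichlet or the natural Neumann condition on the flat part. By (3.2), $u_\mu\to u$ in $W^{1,p}$ as $\mu\to0$. Set $w=\mu+|\nabla u_\mu|^{p-2}$. Tangential difference quotients give, for $k<n$,
$$\int\eta^2w|\nabla\partial_ku_\mu|^2\le c\int w\big(|\partial_ku_\mu-b_k|^2|\nabla\eta|^2+\kappa^2\eta^2|\nabla u_\mu|^2\big).\tag{4.2}$$
Here $\eta$ vanishes near the curved part. The vector $b_k$ is arbitrary in the Neumann case and is zero in the Dirichlet case.

Let $V=\mathcal B(x,\nabla u_\mu)+\mu\nabla u_\mu$. By (4.2) its tangential derivatives are locally integrable, and the system then shows that $Ve_n\in W^{1,1}_{\rm loc}$. By strong monotonicity, $\partial_nu_\mu$ is a locally Lipschitz function of $x$, $Ve_n$ and $\partial_1u_\mu,\dots,\partial_{n-1}u_\mu$. Hence $\nabla u_\mu$ is locally absolutely continuous on almost all coordinate lines. The system and (2.1) give
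$$|\partial_n^2u_\mu|\le c\sum_{k<n}|\nabla\partial_ku_\mu|+c\kappa|\nabla u_\mu|.$$
Letting $\mu\to0$, we obtain
$$\int\eta^2|\nabla F|^2\le c\sum_{k<n}\int|\nabla u|^{p-2}|\partial_ku-b_k|^2|\nabla\eta|^2+c\kappa^2\int\eta^2|\nabla u|^p.\tag{4.3}$$
This proves (i).

For (ii) it suffices to prove (4.1), with $2B$ in place of $8B$, for balls centered on $\partial D$. Write $F_0=|\xi_0|^{(p-2)/2}\xi_0$. In the Neumann case take $b_k=\xi_0e_k$. In the Dirichlet case, the trace and Poincaré inequalities for $u-\xi_0x$ give $|\xi_0e_k|\le c(|\nabla u-\xi_0|)_{D\cap2B}$ for $k<n$. In both cases the right-hand side of (4.3) is at most
$$\frac c{r^2}\int_{D\cap2B}\big(|\xi_0|^{p-2}|\nabla u-\xi_0|^2+|\nabla u-\xi_0|^p\big).$$
We conclude by (3.1). ∎

Observe that
$$|\nabla Z|\le c|F|^{\frac1\beta-1}|\nabla F|,\qquad\frac12+\Big(\frac1\beta-1\Big)\frac{n-2}{2n}=\frac1{q_+}.\tag{4.4}$$
Thus $F\in W^{1,2}$ implies $Z\in W^{1,s}$ for every $s<q_+$.

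To reach the endpoint $q_-$ we use a theorem of Lewis [16]. Let $\mathcal B(x,\xi)$ be a Carathéodory field with $\mathcal B\cdot\xi\ge c_1|\xi|^p$ and $|\mathcal B|\le c_2|\xi|^{p-1}$. Then there is $p_0\in(p-1,p)$, depending only on $n,N,p,c_1,c_2$, such that distributional solutions to $\operatorname{div}\mathcal B(x,\nabla u)=0$ in $W^{1,p_0}_{\rm loc}$ belong to $W^{1,p}_{\rm loc}$. We fix $p_0$ for the constants provided by (2.1).

**Lemma 4.2.** *There exist $q_1>q_+$ and $\sigma\in(0,1]$ with the following property. If $u\in W^{1,p_0}(D\cap B_2)$ solves the model problem, then*
$$\|\nabla Z\|_{L^{q_1}(D\cap B_1)}\le c\,\|Z-\zeta\|_{L^1(D\cap B_2)}\quad\text{for every }\zeta\in\mathbb R^{N\times n}.\tag{4.5}$$
*If $D=\mathbb R^n$ and $m=\big(\int_{B_2}|Z|^{1/3}\big)^3$, then also*
$$\int_{B_1\cap\{|Z|\le s\}}|\nabla Z|^2\le c\,s^\sigma m^{2-\sigma}\quad\text{for }s>0.\tag{4.6}$$

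*Proof.* Near $\partial D$, reflect $u$ oddly in the Dirichlet case and evenly in the Neumann case. The reflected map solves a system covered by Lewis' theorem, so Lemma 4.1(ii) applies.

By Sobolev's inequality, (4.1) yields weak reverse Hölder inequalities for $|\nabla F|$ and for $|F-F_0|$. Gehring's lemma and the usual lowering of the exponent on the right-hand side [13, Chapter 6] give $\varepsilon>0$ such that
$$\|F-F_0\|_{W^{1,2+\varepsilon}(B_{3/2})}\le c_\theta\|F-F_0\|_{L^\theta(B_2)}\quad\text{for all }\theta>0.\tag{4.7}$$

Take $F_0=|\zeta|^{\beta-1}\zeta$ and let $e=\|Z-\zeta\|_{L^1(D\cap B_2)}$. By (3.1),
$$|F-F_0|\le c\min\{|\zeta|^{\beta-1}|Z-\zeta|,\ |Z-\zeta|^\beta\}.$$
Hence (4.7) with $\theta=1$ gives, on $B_{3/2}$,
$$\|\nabla F\|_{L^{2+\varepsilon}}\le c(|\zeta|+e)^{\beta-1}e,\qquad\|F\|_{W^{1,2+\varepsilon}}\le c(|\zeta|+e)^\beta.$$
Now (4.5) follows from (4.4) and the inequalities of Sobolev and Hölder.

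With $F_0=0$ and $\theta=1/(3\beta)$, inequality (4.7) gives $\int_{B_{3/2}}|\nabla F|^2\le cm^{p'}$. If $p>2$, then (4.6) follows with $\sigma=2-p'$, since $|\nabla Z|^2\le c|Z|^{2-p'}|\nabla F|^2$.

If $p=2$, then $Z=F=\nabla u$. Let $\eta$ be a cut-off function between $B_1$ and $B_{3/2}$, and set $I(s)=\int_{\{|Z|\le s\}}\eta^2|\nabla Z|^2$. Differentiate the system in $x_k$ and test it with $\eta^2\chi(|Z|/s)\partial_ku$, where $0\le\chi\le1$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Summing over $k$ gives
$$I(s)\le c\,(I(2s)-I(s))+c\,s\,I(2s)^{1/2}.$$
Thus $I(s)\le\theta_0I(2s)+cs^2$ for some $\theta_0<1$. Since $I\le cm^2$, iteration from $s=m$ yields (4.6). ∎

## 5. A compactness theorem for stress fields

From now on $q$ satisfies (2.3). Since $q\ge q_-$ and $p_0<p$, we can fix exponents $t,t_1$ such that
$$1<t<t_1<q,\qquad(p-1)\frac{nt}{n-t}>p_0.\tag{5.1}$$

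**Theorem 5.1.** *Let $u_j$ be solutions in a ball $U$, with fields $\mathcal A_j\to\mathcal A$ in $\mathfrak A$ and data $f_j\to0$ in $L^1(U)$. Suppose that $Z_j\rightharpoonup Z$ in $W^{1,t}(U)$. Then $\mathcal G(Z)=\nabla u$ for some $u\in W^{1,p_0}(U)$ with $\operatorname{div}\mathcal A(\nabla u)=0$, and*
$$\nabla Z_j\to\nabla Z\quad\text{in measure on }U.$$

*Proof.* *Step 1. The set $\{Z\ne0\}$.* We may assume that $Z_j\to Z$ in $L^t$ and a.e. Then $\nabla u_j\to\mathcal G(Z)$ and $\mathcal A_j(\nabla u_j)\to\mathcal T(Z)$ in $L^1$. Together with (5.1) and the Sobolev embedding, this proves the first assertion. Recall that $\nabla Z_j=0$ a.e. in $\{Z_j=0\}$. Lemmas 3.1 and 3.2 then show that $\nabla Z_j\to\nabla Z$ in measure on $\{Z\ne0\}$.

*Step 2. An estimate at one scale.* Let $\psi(s)=s/(1+s)^2$. We claim that for every $K\ge1$ there is $c_K$, and for every $K,L\ge1$ there is $\delta>0$, with the following property. Consider a solution in $B_2$ such that $Z\in W^{1,t}(B_2)$, the origin is a Lebesgue point of $Z$, and
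$$\|f\|_{L^1(B_2)}\le\delta,\qquad\sup_{r\le2}\,(|\nabla Z|^t)_{B_r}\le K^t,\qquad\frac1{2L}\le|Z(0)|\le\frac1L.$$
Then
$$\int_{B_1\cap\{\frac1{2L}\le|Z|\le\frac1L\}}\min\{|\nabla Z|,1\}^2\le c_KL^{-\sigma}\int_{B_2}\psi(|Z|).\tag{5.2}$$

Poincaré's inequality on dyadic balls gives $(|Z-Z(0)|)_{B_r}\le cKr$ for $r\le2$. Take a sequence of such solutions with $K,L$ fixed and $\delta\to0$. A subsequence satisfies the hypotheses of the theorem. Its limit $Z_\infty$ obeys $\|Z_\infty\|_{L^1(B_2)}\le cK$. It is not identically zero, because $(|Z_\infty|)_{B_r}\ge\frac1{2L}-cKr$.

By Step 1 and (4.6), the upper limit of the left-hand side of (5.2) is at most $cL^{-\sigma}m^{2-\sigma}$, where $m$ is computed for $Z_\infty$. We have $m\le cK$, and Hölder's inequality gives
$$m\le\int_{B_2}\psi(|Z_\infty|)\,\Big(\int_{B_2}(1+|Z_\infty|)\Big)^2\le cK^2\int_{B_2}\psi(|Z_\infty|).$$
The upper limit is therefore at most $c'K^3L^{-\sigma}\int\psi(|Z_\infty|)$. The last integral is positive, and it is the limit of the integrals on the right-hand side of (5.2). So no such sequence can violate (5.2) with $c_K=2c'K^3$. This proves the claim.

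*Step 3. The set $\{Z=0\}$.* We return to the given sequence, and extend $\nabla Z_j$ and $f_j$ by zero. Fix $U'\Subset U$ and $K,L\ge1$, and let $\delta$ be as in Step 2. Let $E_j$ be the set of Lebesgue points of $Z_j$ in $U'$ at which
$$\mathcal M(|\nabla Z_j|^t)\le K^t,\qquad\mathcal Mf_j\le\delta/|B_2|.$$
The weak-type inequality gives $\limsup_j|U'\setminus E_j|\le CK^{-t}$, with $C$ independent of $K$ and $L$.

Set $r_k=L2^{-k}$ and choose $k_0$ with $2r_{k_0}<\operatorname{dist}(U',\partial U)$. For $k\ge k_0$ let
$$E_{j,k}=E_j\cap\{2^{-k-1}<|Z_j|\le2^{-k}\}.$$
Cover $E_{j,k}$ by balls of radius $r_k$ with $r_k$-separated centers in $E_{j,k}$. The doubled balls have bounded overlap. After the scaling (3.3) with $r=r_k$ and $\mu=1$, Step 2 applies on each of them. Hence
$$\int_{E_{j,k}}\min\{|\nabla Z_j|,1\}^2\le c\,c_KL^{-\sigma}\int_U\psi\big(2^k|Z_j|/L\big).$$
The sum $\sum_{k\in\mathbb Z}\psi(2^ks)$ is bounded independently of $s\ge0$. Summation over $k$ therefore gives
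$$\limsup_j\int_{U'\cap\{|Z_j|\le2^{-k_0}\}}\min\{|\nabla Z_j|,1\}^2\le c\,c_KL^{-\sigma}|U|+CK^{-t}.$$
Since $Z_j\to0$ a.e. in $\{Z=0\}$, the same bound holds for the integral over $U'\cap\{Z=0\}$. Let $L\to\infty$ and then $K\to\infty$. We find that $\nabla Z_j\to0=\nabla Z$ in measure on $\{Z=0\}$. ∎

**Corollary 5.2.** *Let $U$ be a bounded Lipschitz domain. For every $\varepsilon>0$ there is $c_\varepsilon$ such that every solution in $U$ with $Z\in W^{1,t_1}(U)$ satisfies*
$$\|\nabla Z\|_{L^t(U)}\le\varepsilon\|\nabla Z\|_{L^{t_1}(U)}+c_\varepsilon\big(\|f\|_{L^1(U)}+\|Z\|_{L^1(U)}\big).$$

*Proof.* Otherwise, by (3.3), there are solutions with $\|\nabla Z_j\|_{L^{t_1}}=1$ and $\|\nabla Z_j\|_{L^t}\ge\varepsilon$, such that $f_j$ and $Z_j$ tend to zero in $L^1$. By Theorem 5.1, $\nabla Z_j\to0$ in measure along a subsequence, hence in $L^t$. This is a contradiction. ∎

## 6. Local and global estimates

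**Lemma 6.1.** *Let $\Omega$ be $\mathbb R^n$ or a domain as in Theorem 2.2. There is $c_0$ such that, for every $K\ge1$, some $\delta\in(0,\frac12)$ has the following property. Let $x\in\Omega$, $0<r\le\delta$ and $\mu>0$. Let $u$ be a solution in $U=\Omega\cap B_{2r}(x)$ which satisfies (1.2) or (1.3) on $\partial\Omega\cap B_{2r}(x)$. Suppose that $Z\in W^{1,t}(U)$ and*
$$\int_U|\nabla Z|^t\le\mu^t|B_{2r}|,\qquad\int_U(|f|+|Z|)\le\delta\mu|B_{2r}|.$$
*Then*
$$\big|\Omega\cap B_r(x)\cap\{|\nabla Z|>K\mu\}\big|\le c_0K^{-q_1}r^n.$$

*Proof.* Take any sequence of such configurations with $\delta_j\to0$, and rescale it by (3.3). We obtain solutions in sets $U_j=\Omega_j\cap B_2$. With $\zeta_j=(Z_j)_{U_j}$ and $m_j=|\zeta_j|$, they satisfy
$$\|\nabla Z_j\|_{L^t(U_j)}\le c,\qquad\|f_j\|_{L^1(U_j)}\to0,\qquad r_j\to0,\qquad r_jm_j\to0.$$
After rotations and passage to a subsequence, either $U_j=B_2$, or $U_j=B_2\cap\{x_n>\varphi_j(x')\}$. In the latter case $\varphi_j$ converges to a nonpositive constant and $|\nabla\varphi_j|\le cr_j$. Thus $U_j$ converges to $D\cap B_2$, with $D$ as in Section 4.

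For large $j$ the sets $U_j$ are star-shaped with respect to $B_{1/2}(e_n)$. Hence the maps $Y_j=Z_j-\zeta_j$ have extensions with $\|Y_j\|_{W^{1,t}(B_2)}\le c$. We may assume that $Y_j\to Y$ weakly in $W^{1,t}$, strongly in $L^t$, and a.e. It suffices to show that, along a subsequence,
$$\nabla Y_j\to\nabla Y\ \text{ in measure on }D\cap B_2,\qquad\|\nabla Y\|_{L^{q_1}(D\cap B_1)}\le c_1,\tag{6.1}$$
with $c_1$ independent of the sequence. Indeed, (6.1) gives
$$\limsup_j\big|U_j\cap B_1\cap\{|\nabla Z_j|>K\}\big|\le(c_1/K)^{q_1},$$
and the lemma follows by contradiction with $c_0=2c_1^{q_1}$.

*Case 1: $\zeta_j\to\zeta$.* Let $Z=Y+\zeta$. In $L^1(B_2)$ we have
$$\chi_{U_j}\nabla u_j\to\chi_D\,\mathcal G(Z),\qquad\chi_{U_j}\mathcal A_j(\nabla u_j)\to\chi_D\,\mathcal T(Z).$$
The first convergence preserves the Dirichlet condition, as one sees by extending $u_j$ by zero. The second preserves the weak form of the Neumann condition. Thus $\mathcal G(Z)$ is the gradient of a $W^{1,p_0}$ solution to the model problem. Property (6.1) follows from (4.5) and from Theorem 5.1, applied on interior balls.

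*Case 2: $m_j\to\infty$.* We may assume that the tensors $a$ and $S$ associated with $\mathcal A_j$ and $\zeta_j$ converge. Denote the limits again by $a$ and $S$. By (2.2), $\mathcal L_j(Z_j)$ converges a.e. to a constant element of $\mathfrak L$. Lemmas 3.1 and 3.2 give the convergence in (6.1).

Let $\xi_j=\mathcal G(\zeta_j)$. Define $v_j$, with mean zero on $U_j$, and $V_j$ by
$$\nabla v_j=m_j^{2-p'}(\nabla u_j-\xi_j),\qquad V_j=\mathcal T_j(Z_j)-\mathcal T_j(\zeta_j).$$
Both fields are bounded by $c|Y_j|$, and they converge a.e. to $SY$ and $aSY$, respectively. Hence $SY=\nabla v$, where $\|v\|_{W^{2,t}(D\cap B_2)}\le c$ and $\operatorname{div}(a\nabla v)=0$.

The maps $v_j$ and $V_j$ are bounded in $W^{1,t}(U_j)$, so their traces on the graphs of $\varphi_j$ converge in $L^1_{\rm loc}$ to those of $v$ and $a\nabla v$. In the Dirichlet case, since $m_j^{2-p'}|\xi_j|=m_j$, the gradient of $x'\mapsto v_j(x',\varphi_j(x'))$ has oscillation at most $cm_jr_j$. In the Neumann case, the same bound holds for the oscillation of $V_j\nu=-\mathcal T_j(\zeta_j)\nu$.

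As $m_jr_j\to0$, the map $v$ has affine Dirichlet data or constant Neumann data on $\partial D\cap B_2$. The theory of strongly elliptic systems with constant coefficients [1] gives $|\nabla^2v|\le c$ in $D\cap B_1$. This completes the proof of (6.1). ∎

*Proof of Theorems 2.1 and 2.2.* *Step 1. Smooth data.* Let $(U',U)=(\Omega,\Omega)$ in the global case, with $f\in C_0^\infty(\Omega)$. In the local case let $(U',U)=(B_1,B_2)$, and assume that $u$ is a solution with smooth datum near $\overline{B_2}$. Fix $s\in[t_1,q)$. By Lemma 4.1 and (4.4), $Z\in W^{1,s}(U)$. All constants below are independent of $s$.

Set $g=|\nabla Z|\chi_U$ and $h=(|f|+|Z|)\chi_U$. Given $K\ge1$, let $\delta$ be as in Lemma 6.1, and let
$$\mu>\mu_0:=|B_{\delta/5}|^{-1/t}\|g\|_{L^t}.$$
For a.e. $x\in U'$ with $g(x)>K\mu$ and $\mathcal Mh(x)\le\delta\mu$, there is a largest radius $r_x$ such that $(g^t)_{B_{r_x}(x)}=\mu^t$. It satisfies $r_x<\delta/5$.

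Select disjoint balls $B^i$ among these, so that the balls $5B^i$ cover all such points. Lemma 6.1 applies to each $5B^i$, and $|B^i|\le c\mu^{-t}\int_{B^i\cap\{g>\mu/2\}}g^t$. Therefore
$$|U'\cap\{g>K\mu\}|\le cK^{-q_1}\mu^{-t}\int_{\{g>\mu/2\}}g^t+|\{\mathcal Mh>\delta\mu\}|.$$
Multiply by $sK^s\mu^{s-1}$ and integrate over $\mu>\mu_0$. The maximal theorem gives
$$\int_{U'}g^s\le cK^{q-q_1}\int_Ug^s+c_K\big(\|h\|_{L^s}^s+\|g\|_{L^t}^s\big).$$
Since $q<q_1$, the first coefficient is small for large $K$. We estimate $\|g\|_{L^t}$ by Corollary 5.2, and we interpolate $\|Z\|_{L^s}$ between $\|\nabla Z\|_{L^s}$ and $\|Z\|_{L^1}$. For every $\varepsilon>0$ we obtain
$$\|\nabla Z\|_{L^s(U')}\le\varepsilon\|\nabla Z\|_{L^s(U)}+c_\varepsilon\big(\|f\|_{L^s(U)}+\|Z\|_{L^1(U)}\big).\tag{6.2}$$

*Step 2. Absorption.* In the global case take $\varepsilon=\frac12$. Use the energy estimate $\|Z\|_{L^{p'}}\le c\|f\|_{L^q}$ and let $s\to q$. This gives (1.4).

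In the local case, let $\Phi<\infty$ be the supremum of $r^{n+1-n/s}\|\nabla Z\|_{L^s(B_r(x))}$ over all balls with $B_{2r}(x)\subset B_2$. Cover $B_r(x)$ by $c(n)$ balls of radius $r/4$ centered in it, and apply the rescaled form of (6.2) to each. This gives
$$\Phi\le c\varepsilon\Phi+c_\varepsilon\big(\|f\|_{L^s(B_2)}+\|Z\|_{L^1(B_2)}\big).$$
Choose $\varepsilon$ small and let $s\to q$. The estimate of Theorem 2.1 follows by scaling.

*Step 3. General data.* Approximate $f$ in $L^q$ by functions $f_k\in C_0^\infty$, with zero mean in the Neumann case. Let $u_k$ be the corresponding solutions. In the local case they are taken in a ball slightly larger than $B_{2R}$, with the boundary values of $u$. By (3.2), $\nabla u_k\to\nabla u$ in $L^p$. The estimates pass to the limit by weak lower semicontinuity. ∎

## 7. Optimality of the range

We begin with a convex extension lemma. Results of this kind are known, see [12]. We include a short proof.

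**Lemma 7.1.** *Let $M$ be a smooth submanifold, without boundary, of a Euclidean space. Let $\Sigma\subset M$ be compact, and let $\Sigma'$ be a compact neighborhood of $\Sigma$ in $M$. Let $\xi$ and $V$ be smooth $\mathbb R^{N\times n}$-valued maps near $\Sigma'$. Suppose that the kernel $\mathcal K(z,w)=V(z)\cdot\xi(w)$ satisfies, for some $c>0$,*
$$\mathcal K(z,z)=1,\qquad|\mathcal K(z,w)|\le1-c|z-w|^2\qquad\text{for }z,w\in\Sigma'.\tag{7.1}$$
*Then there is a regular norm $H$ such that $H(\xi)=1$ and $\nabla H(\xi)=V$ on $\Sigma$.*

*Proof.* For small $\varepsilon>0$ define
$$G(P)=\max_{z\in\Sigma',\,\pm}\big\{\pm V(z)\cdot P+\varepsilon|P\mp\xi(z)|^2\big\}.$$
Then $G$ is even, and $G-\varepsilon|P|^2$ is convex. By (7.1) and compactness, $\min\mathcal K>-1$.

Let $P=\xi(w)$ with $w\in\Sigma$. By (7.1), the maximum is attained only at $z=w$ with the upper sign, and it is nondegenerate. By the implicit function theorem, $G$ is smooth in a symmetric neighborhood $O$ of $\pm\xi(\Sigma)$. Moreover, $G(\xi(w))=1$ and $\nabla G(\xi(w))=V(w)$.

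Let $\chi\in C_0^\infty(O)$ be even and equal to $1$ near $\pm\xi(\Sigma)$, and let $G_\delta$ be a radial mollification of $G$. Then $\nabla^2G_\delta\ge2\varepsilon\,\mathrm{Id}$, while $\chi(G-G_\delta)\to0$ in $C^2$. So $\widetilde G=G_\delta+\chi(G-G_\delta)$ is smooth, even and uniformly convex for small $\delta$.

The gauge $H$ of $\{\widetilde G\le1\}$ is a regular norm. At $\xi(w)$ it equals $1$, and its gradient is a multiple of $V(w)$. The multiple is $1$ by Euler's identity. ∎

**Proposition 7.2.** *Let $\tau\in\mathbb R$ be such that $\gamma:=n-\tau p\notin[0,2]$. There exist a regular norm $H$ and a map $u$, smooth and homogeneous of degree $1-\tau$ in $\mathbb R^n\setminus\{0\}$, such that $\mathcal A_H(\nabla u)$ is nonconstant and divergence-free in $\mathbb R^n\setminus\{0\}$.*

*Proof.* Let $\kappa=\tau(p-1)$, and let $\nabla_T$ and $\Delta_T$ denote the gradient and the Laplacian on $\mathbb S^{n-1}$. Given an odd polynomial $\phi$ of one variable, write $\phi(x\cdot y)=\Psi(x)\cdot Y(y)$, where $\Psi$ and $Y$ are odd polynomial maps into some $\mathbb R^N$. On the sphere define
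$$\xi(y)=(1-\tau)Y\otimes y+\nabla_TY,\qquad V(x)=-\Delta_T\Psi\otimes x+(n-1-\kappa)\nabla_T\Psi.$$
The map $u=|x|^{1-\tau}Y(x/|x|)$ has gradient $|x|^{-\tau}\xi(x/|x|)$, and $|x|^{-\kappa}V(x/|x|)$ is divergence-free.

Both $\xi$ and $V$ are even, so they are defined on $M=\{x\otimes x:|x|=1\}$. Put $\theta=x\cdot y$ and $v=1-\theta^2=\frac12|x\otimes x-y\otimes y|^2$. By Lemma 7.1 with $\Sigma=M$, it suffices to choose $\phi$ so that
$$\mathcal K=1\ \text{ for }v=0,\qquad|\mathcal K|\le1-cv.\tag{7.2}$$
Note that (7.2) also forces $V$ to be nonconstant.

Let $\psi=-(1-\theta^2)\phi''+(n-1)\theta\phi'$, so that $-\Delta_T\Psi(x)\cdot Y(y)=\psi(\theta)$. We also have $\nabla_T\Psi(x)\cdot\nabla_TY(y)=\theta\psi+(n-2)v\phi'$. Expanding $V(x)\cdot\xi(y)$ gives
$$\mathcal K=\gamma\theta\psi+v(\psi'+b\phi'),\qquad b=(n-1-\kappa)(n-1-\tau).$$
For a polynomial $g$, choose $\phi$ by
$$\phi'(\theta)=\bar g(v):=\frac12\int_0^1g(v\varrho)\varrho^{\frac{n-3}2}\,d\varrho.$$
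Then $\psi=\theta g(v)$, and
$$\mathcal K=(1-v)(\gamma g-2vg')+v(g+b\bar g).\tag{7.3}$$
It is enough to achieve (7.2) in formula (7.3) with a smooth $g$. Indeed, replacing $g$ by a $C^2$-close polynomial with the same value at $0$ changes $\mathcal K$ by an arbitrarily small multiple of $v$.

Take $g=\gamma^{-1}(1+s)^{-a}$, where $s=Lv$ and $L\ge1$. Choose $a=1$ if $\gamma>2$, and $a=-\gamma/2$ if $\gamma<0$. Then $\gamma g-2vg'$ equals
$$\frac{1+(1+2/\gamma)s}{(1+s)^2}\quad\text{if }\gamma>2,\qquad\qquad(1+s)^{-a-1}\quad\text{if }\gamma<0.$$
In both cases it equals $1$ at $s=0$, and lies between $0$ and $1-2c\min\{s,1\}$ for some $c=c(\gamma)>0$.

The function $g+b\bar g$ depends only on $s$, is bounded, and tends to $0$ as $s\to\infty$. Since $v\le\min\{1,s/L\}$, the last term in (7.3) is at most $c\min\{s,1\}$ in absolute value when $L$ is large. This proves (7.2). ∎

*Proof of Theorem 2.3.* We may assume that $0\in\Omega$. Choose $\tau$ so that $\kappa=\tau(p-1)=\frac nq-1$. Then $q>q_+$ means $\gamma>2$, and $q<q_-$ means $\gamma<0$. Let $u$ and $H$ be given by Proposition 7.2. The function $|\nabla(\mathcal A_H(\nabla u))|^q$ is nonzero and homogeneous of degree $-n$, so it is not integrable near $0$. Let $\eta\in C_0^\infty(\Omega)$ equal $1$ near $0$.

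If $\gamma>2$, then $u\in W^{1,p}_{\rm loc}(\mathbb R^n)$. Since $\kappa<n-1$, its stress is divergence-free across the origin. As $\mathcal A_H$ is locally Lipschitz, the map $\eta u$ proves (i).

If $\gamma<0$, consider $u_\varepsilon=\eta\,(1-\eta(\cdot/\varepsilon))\,u$. By scaling, the $L^q$ norm of its datum is independent of $\varepsilon$ for small $\varepsilon$. The $W^{1,q}$ norm of its stress tends to infinity as $\varepsilon\to0$. This proves (ii). ∎

## 8. Subquadratic growth

*Proof of Theorem 2.4.* We first construct a solution of the homogeneous system in dimension $n=d+1$, with $d\in\{1,2\}$. Write $x=(x',x_n)$. Choose $\alpha$ as follows.

- If $d=2$, set $q=1$ and take $\frac2p<\alpha<\frac1{p-1}$. This is possible precisely because $p<2$.
- If $d=1$, take $\alpha>\frac1p$ with $q(1-\alpha(p-1))\ge1$. This is possible because $q>p$.

*Step 1. A self-similar cell.* Let $\ell$ be the larger eigenvalue of a high power of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Diagonalizing this matrix produces a lattice $\mathbb L\subset\mathbb R^2$ which is mapped onto itself by $(x_n,y_n)\mapsto(\ell x_n,y_n/\ell)$.

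Let $Q$ be the open unit ball of $\mathbb R^d$. Let $Q_i=a_i+\ell^{-1}Q$, for $i=1,\dots,J$, be balls with disjoint closures contained in $\{|x'|<\frac12\}$. If $d=1$, take $J=1$ and $a_1=0$. If $d=2$, take $c\ell^2\le J\le\ell^2$, with an absolute constant $c>0$. For large $\ell$,
$$J\,\ell^{\,q(1-\alpha(p-1))-d}\ge1,\qquad\text{and}\qquad J\ell^{-p\alpha}<2^{-p\alpha}\ \text{ if }d=2.\tag{8.1}$$
Set $P=\overline Q\setminus\bigcup_iQ_i$. Let $\mathcal C$ be the attractor of the maps $x'\mapsto a_i+x'/\ell$.

There is a smooth field $\Xi$ on $P$ with $\operatorname{div}\Xi>0$ such that
$$\Xi=|x'|^{p\alpha-2}x'\ \text{ for }|x'|\ge\tfrac12,\qquad\Xi=|x'-a_i|^{p\alpha-2}(x'-a_i)\ \text{ near }\partial Q_i.$$
For $d=1$, use the first formula on all of $P$. For $d=2$, start from any smooth field with these boundary forms. Its divergence is positive near the boundary of $P_0=P\cap\{|x'|\le\frac12\}$, and has integral $2\pi(2^{-p\alpha}-J\ell^{-p\alpha})>0$ over $P_0$. The interior of $P_0$ is connected, so adding a field compactly supported there makes the divergence positive everywhere.

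Let $\rho$ be a smooth nondecreasing function of $|x'|$, equal to $1/\ell$ for $|x'|\le\frac12$ and to $1$ near $|x'|=1$. Define
$$\Theta=\rho^2\,\Xi,\qquad W=\operatorname{div}\Theta,\qquad\vartheta=\frac{2\,\Theta\cdot\nabla\rho}{\rho W}.$$
Since $\Xi\cdot\nabla\rho\ge0$ and $\operatorname{div}\Xi>0$, we have $W>0$ and $0\le\vartheta\le\vartheta_0<1$ on $P$.

*Step 2. The manifold.* Consider $X=P\times Q\times(\mathbb R^2/\mathbb L)$, with coordinates $x'$, $y'$ and $(x_n,y_n)$. The map
$$T_i(x;y)=\big(\ell(x'-a_i),\ \ell x_n;\ a_i+y'/\ell,\ y_n/\ell\big)$$
sends the boundary part $\{x'\in\partial Q_i\}$ diffeomorphically onto $\{x'\in\partial Q,\ y'\in Q_i\}$. Glue these parts by $T_i$, and discard the remaining boundary points. The result is a smooth manifold $M$ without boundary. It has an atlas whose transition maps are locally of the form
$$(x,y)\mapsto(sx+x_0,\ y/s+y_0),\qquad s>0.\tag{8.2}$$
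The image $\Sigma$ of $\{y'\in\mathcal C\}$ in $M$ is compact. Embed $M$ as a closed submanifold of a Euclidean space, and fix a compact neighborhood $\Sigma'$ of $\Sigma$.

A *function of degree $k$* is a family of functions in the charts which is multiplied by $s^k$ under (8.2). Equivalently, it is $\rho^k$ times a function on $M$. By Step 1, $\rho$, $\Theta$ and $W$ are smooth on $M$, with degrees $1$, $1+p\alpha$ and $p\alpha$. Differentiation in $x$ lowers the degree by one.

*Step 3. The kernel.* Let $g\in C^\infty([0,\infty))$ be convex, with $g(0)=1$ and $g=0$ on $[1,\infty)$. Then
$$1-g(s)\ge\min\{s,1\},\qquad0\le-sg'(s)\le1-g(s).$$
For $h,k\in\mathbb R^n$ put $s=|h|^2+|k|^2$. Take $\varphi\in C_0^\infty(1,2)$ with integral $1$, and define
$$\Gamma(h,k)=g(s)-\frac1L\varphi\Big(\frac{h_n}L\Big)\int_{\mathbb R}g(s)\,dh_n,\qquad\Gamma_\vartheta=\Gamma-\frac\vartheta2\big(h\cdot\nabla_h-k\cdot\nabla_k\big)\Gamma.$$
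For $h_n\le L$ we have $|\Gamma_\vartheta|\le g+\vartheta(1-g)$. For $h_n\ge L\ge1$ we have $|\Gamma_\vartheta|\le c/L$. Fixing $L$ large, we get
$$\Gamma_\vartheta(0,0)=1,\qquad|\Gamma_\vartheta|\le1-c\min\{s,1\}\qquad\text{for }0\le\vartheta\le\vartheta_0.\tag{8.3}$$
Since $\int\Gamma\,dh_n=0$, we can write $\Gamma=\partial_{h_n}\Upsilon$ with $\Upsilon\in C_0^\infty(\mathbb R^{2n})$.

For nearby points $z=(x,y)$ and $w=(\tilde x,\tilde y)$ of a chart, set
$$m=\frac{x'}{p'}+\frac{\tilde x'}p,\qquad b(z,w)=\varepsilon\rho(m)\,\Theta(m)\,\Upsilon\Big(\frac{\tilde x-x}{\varepsilon\rho(m)},\ \frac{\rho(m)(\tilde y-y)}\varepsilon\Big)\in\mathbb R^d.$$
The arguments of $\Upsilon$ are invariant under (8.2), and $b$ vanishes unless $|z-w|\le c\varepsilon$. For small $\varepsilon$ we may thus extend $b$ by zero to a neighborhood of $\Sigma'\times\Sigma'$. We regard it as a function of degree $1+\alpha(p-1)$ in $z$ and $1+\alpha$ in $w$. These degrees add up to the degree of $\rho\Theta$, as they must. Define
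$$\mathcal K(z,w)=W(z)^{-\frac1{p'}}W(w)^{-\frac1p}\sum_{i\le d}\big(\partial_{x_i}\partial_{\tilde x_n}-\partial_{x_n}\partial_{\tilde x_i}\big)b_i.\tag{8.4}$$
This function has degree zero in each variable.

Since $\partial_{x_n}b=-\partial_{\tilde x_n}b$, the sum in (8.4) equals
$$\sum_{i\le d}(\partial_{x_i}+\partial_{\tilde x_i})\big(\Theta_i(m)\Gamma\big)=W(m)\,\Gamma_{\vartheta(m)},$$
where $\Gamma$ and $\Gamma_\vartheta$ have the same arguments as $\Upsilon$. By the choice of $m$,
$$\frac{W(m)}{W(z)^{1/p'}W(w)^{1/p}}=1+O(|\tilde x-x|^2)=1+O(\varepsilon^2s).$$
The quantity $s$ is bounded on the support of $\Gamma$. Hence (8.3) implies (7.1) for small $\varepsilon$, which we now fix.

*Step 4. Reduction to finitely many components.* Extend the function
$$\hat b(z,w)=\rho(z)^{-1-\alpha(p-1)}\rho(w)^{-1-\alpha}\,b(z,w)$$
smoothly from a neighborhood of $\Sigma'\times\Sigma'$ to the ambient space. Taylor's formula gives
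$$\hat b=\sum_{|\nu|\le3}b_\nu(z)(w-z)^\nu+\sum_{|\nu|=4}R_\nu(z,w)(w-z)^\nu,$$
with smooth coefficients. Replace each $R_\nu$ by a $C^2$-close polynomial. This changes (8.4) by an arbitrarily small multiple of $|z-w|^2$, so (7.1) persists.

Now $\hat b$ is a polynomial in $w$. Hence
$$b_i(z,w)=\Psi_i(z)\cdot u(w),\qquad u(w)=\big(\rho(w)^{1+\alpha}w^\nu\big)_{|\nu|\le\nu_0}\in\mathbb R^N,$$
where $\nu_0\ge4$ and each $\Psi_i$ has degree $1+\alpha(p-1)$. Define $V$ by
$$Ve_i=-\partial_{x_n}\Psi_i\quad(i\le d),\qquad Ve_n=\sum_{i\le d}\partial_{x_i}\Psi_i.\tag{8.5}$$
Then $\mathcal K(z,w)=(W^{-1/p'}V)(z)\cdot(W^{-1/p}\nabla_xu)(w)$. Lemma 7.1 and homogeneity yield a regular norm $H$ such that
$$\mathcal A_H(\nabla_xu)=V\quad\text{on }\Sigma.\tag{8.6}$$

In each chart, $V$ is injective on $\Sigma$. Indeed, $V(z)=V(w)$ implies $\mathcal K(z,w)\mathcal K(w,z)=1$, and hence $z=w$ by (7.1). By compactness of $\mathcal C\times\mathbb R^2/\mathbb L$, it follows that
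$$\int_{P\times(t,t+1)}|\nabla_xV(x,y)|^q\,dx\ge c>0\qquad\text{for all }y'\in\mathcal C\text{ and }t,y_n\in\mathbb R.\tag{8.7}$$

*Step 5. The solution.* The set $\overline Q\setminus\mathcal C$ is tiled by copies of $P$. Those of generation $j$ have size $\ell^{-j}$, and there are $J^j$ of them. Fix $y_0\in\mathcal C\times\{0\}$. If $x'$ lies in the copy with address $(i_1,\dots,i_j)$, associate with $x$ the point $T_{i_j}\cdots T_{i_1}(x;y_0)\in\Sigma$.

Given a function of degree $k$, evaluate it at this point in the coordinates of $X$, and multiply by $\ell^{-jk}$. This defines a smooth function on $(Q\setminus\mathcal C)\times\mathbb R$, and the operation commutes with differentiation in $x$. We keep the same names for the resulting functions. They satisfy $\rho\approx\operatorname{dist}(x',\mathcal C)$ and
$$|\nabla^ku|\le c\rho^{1+\alpha-k},\qquad|\nabla^k\Psi_i|\le c\rho^{1+\alpha(p-1)-k},\qquad k=0,1,2.\tag{8.8}$$
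So $u$ and $\Psi_i$, extended by zero on $\mathcal C\times\mathbb R$, are of class $C^1$ in $Q\times\mathbb R$. By (8.5) and (8.6), $\operatorname{div}\mathcal A_H(\nabla u)=0$ in $Q\times\mathbb R$ in the sense of distributions.

Consider any ball centered on $\mathcal C\times\mathbb R$. For large $j$ it contains at least $cJ^j\ell^j$ disjoint blocks of generation $j$, each a copy of $P\times(0,1)$ scaled by $\ell^{-j}$. By (8.7), their total contribution to $\int|\nabla V|^q$ is at least
$$c\,\big(J\ell^{\,q(1-\alpha(p-1))-d}\big)^j.$$
By (8.1) the sum over $j$ diverges. Thus, in that ball, $V\notin BV$ if $d=2$, and $V\notin W^{1,q}$ if $d=1$.

For $n>3$, regard the three-dimensional solution as independent of the additional variables. The norm on $\mathbb R^{N\times n}$ is obtained from Lemma 7.1 after adding zero columns to $\nabla_xu$ and $V$, which does not change $\mathcal K$.

*Step 6. Localization.* Among the components of $u$ are $u_0=\rho^{1+\alpha}$ and $u_l=\rho^{1+\alpha}w_l$, where the $w_l$ are the coordinates of the embedding of $M$. For every $e\in\mathbb R^n$,
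$$(\nabla u_l+u_le)-w_l(\nabla u_0+u_0e)=\rho^{1+\alpha}\nabla w_l.$$
The $w_l$ are bounded, and $\sum_l|\nabla w_l|\ge c/\rho$ because the embedding is an immersion. Therefore
$$|\nabla u+u\otimes e|\ge c\rho^\alpha\quad\text{for all }e\in\mathbb R^n.\tag{8.9}$$

Let $B$ be a small ball centered on $\{x'\in\mathcal C\}$. Let $\eta$ be smooth, positive in $B$ and zero outside. Assume that $\eta=1$ near the center and $\eta=\exp(-1/\operatorname{dist}(\cdot,\partial B))$ near $\partial B$. With $e=\nabla\log\eta$, we have in $B$
$$\mathcal A_H(\nabla(\eta u))=\eta^{p-1}(V+R),\qquad R=\mathcal A_H(\nabla u+u\otimes e)-\mathcal A_H(\nabla u).$$
Since $p<2$, inequality (8.9) gives $|\nabla^k\mathcal A_H|\le c\rho^{\alpha(p-1-k)}$, for $k=1,2$, on the segment from $\nabla u$ to $\nabla u+u\otimes e$. Together with (8.8), this yields
$$|R|\le c\rho^{1+\alpha(p-1)}|e|,\qquad|\nabla R|\le c\rho^{\alpha(p-1)}\big(|e|+\rho|\nabla e|\big).$$
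Hence $\eta^{p-1}R$, extended by zero, is Lipschitz. Also, $\operatorname{div}(\eta^{p-1}V)=V\nabla(\eta^{p-1})$ is bounded. Thus $\eta u\in C^1_0$ has a bounded datum, and its stress equals $V$ near the center of $B$. A translation and a dilation place its support in $\Omega$. ∎

**Remark 8.1.** For $d=1$, the construction in Steps 1–5 works for every $p>1$ and every $\alpha>1/p$. Replacing $u$ and $\Psi_1$ by zero for $x_1<0$ gives a nontrivial planar solution that vanishes on an open set. So the set $\{Z=0\}$ in Theorem 5.1 can indeed have positive measure for a nontrivial limit.
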